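\documentclass[a4paper,10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsthm,amsmath,a4wide,hyperref}
\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}{Lemma}
\newtheorem{Proposition}{Proposition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fS}{\mathfrak{S}}

\begin{document}

\title{Sums of a prime and a smooth number, and smooth shifted primes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every large integer $N$ is the sum of a prime and a positive integer with no prime factor above $\exp(\sqrt{\log N}(\log\log N)^4)$, and that $p-1$ is equally smooth for infinitely many primes $p$. The best previous bound for $p-1$ was $p^{o(1)}$. It follows that the largest number of preimages under Euler's function of an integer up to $X$ is $X^{1-(\log\log X)^{-1+o(1)}}$. The proofs use the recent zero-free half-plane for Dirichlet $L$-functions.
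\end{abstract}

\section{Introduction}

\subsection{Statements of results}

This paper concerns primes $p$ for which $N-p$, or $p-h$, has only small prime factors. Let $P^+(n)$ be the largest prime factor of $n$ and put
\[
y(x):=\exp\big(\sqrt{\log x}\,(\log\log x)^4\big).
\]
Our first theorem solves a binary problem of Goldbach type for all large integers.

\begin{Theorem}\label{thm_sum}
For every sufficiently large integer $N$, there are at least $N\exp(-\sqrt{\log N})$ primes $p<N$ with $P^+(N-p)\le y(N)$.
\end{Theorem}

We know of no bound of the form $N^{o(1)}$ in the literature that holds for every $N$. For the related problem in which both summands are smooth, Balog \cite{Bal} obtained the bound $N^{0.2696}$, which Jain \cite{Jai} has lowered to $N^{0.2441}$.

The same argument applies to shifted primes.

\begin{Theorem}\label{thm_shift}
Let $x$ be sufficiently large and let $h$ be an integer with $1\le|h|\le x/20$. Then there are at least $x\exp(-\sqrt{\log x})$ primes $h<p\le x$ with $P^+(p-h)\le y(x)$.
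\end{Theorem}

The question of how smooth $p-1$ can be goes back to Erd\H{o}s \cite{Erd}. Baker and Harman \cite{BH} had $x^{0.2961}$ in place of $y(x)$, and Lichtman \cite{Lic} had $x^{0.2844}$. The OpenAI preprints \cite{OAIb,OAIc} reach $x^{\epsilon}$ for every fixed $\epsilon>0$, and the second gives an asymptotic formula in that range.

Smooth shifted primes produce popular values of Euler's function. Let
\[
\Phi(X):=\max_{n\le X}\#\{m:\phi(m)=n\}.
\]
Pomerance \cite{Pom} proved that
\begin{equation}\label{eq_pom}
\Phi(X)\le X\exp\Big(-(1+o(1))\frac{\log X\log\log\log X}{\log\log X}\Big)
\end{equation}
and conjectured that equality holds. The best lower bound so far is $X^{1-o(1)}$, from \cite{OAIb}. We match (\ref{eq_pom}) up to the power of $\log\log\log X$.

\begin{Theorem}\label{thm_totient}
There is an absolute constant $C$ such that, for all large $X$,
\[
\Phi(X)\ge X\exp\Big(-C\,\frac{\log X(\log\log\log X)^8}{\log\log X}\Big).
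\]
Hence $\Phi(X)=X^{1-(\log\log X)^{-1+o(1)}}$.
\end{Theorem}

\begin{center}
\begin{tabular}{c||c|c|c||c}
 & \cite{BH} & \cite{Lic} & \cite{OAIb} & This paper\\ \hline
$P^+(p-1)$ & $p^{0.2961}$ & $p^{0.2844}$ & $p^{o(1)}$ & $\exp((\log p)^{1/2+o(1)})$\\
$\Phi(X)$ & $X^{0.7039}$ & $X^{0.7156}$ & $X^{1-o(1)}$ & $X^{1-(\log\log X)^{-1+o(1)}}$
\end{tabular}
\end{center}

All three theorems depend on the following result, the quasi-Riemann hypothesis, which we quote from the preprint \cite{OAIa}.

\medskip
\noindent\textbf{Theorem A.} \textit{No Dirichlet $L$-function has a zero with real part greater than $7/8$.}
\medskip

\noindent\textbf{Remark.} Theorem A is the only result that our proofs take from a preprint, and it enters only through Lemma \ref{lem_qrh}. One expects that $N-p$ and $p-1$ can be much smoother still, with all prime factors below a power of the logarithm. This remains open, as does equality in (\ref{eq_pom}).

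\subsection{Notation}

We write $n\sim M$ for $M<n\le2M$, and $e(\theta):=e^{2\pi i\theta}$. The functions $\mu,\Lambda,\phi,\tau,\tau_3$ and the Ramanujan sum $c_q$ have their usual meanings. The symbol $\|\cdot\|$ is the operator norm of a matrix, or the distance from a real number to $\Z$. For $k\ne0$ put
\[
\fS(k):=\prod_{p\mid k}\frac p{p-1}\prod_{p\nmid k}\Big(1-\frac1{(p-1)^2}\Big),
\]
so that $\fS(k)\ge1$ for even $k$.

Throughout, $x$ is large, $\LL:=\log x$, and $h$ is an integer with $1\le|h|\le x$. Implied constants are absolute, and $o(1)$ is uniform in $h$. Set
\[
j:=\Big\lfloor\frac{\sqrt\LL}{(\log\LL)^3}\Big\rfloor,\qquad J:=\Big\lfloor\frac{\LL}{(\log\LL)^{5/2}}\Big\rfloor,\qquad D:=\exp\Big(\frac{\sqrt\LL}{(\log\LL)^{7/4}}\Big),\qquad\eta:=\frac1{2000}.
\]
There are $(2+o(1))\LL/\log\LL$ primes $p\sim2\LL$, and at most $\LL/\log\LL$ of them divide $h$. Let $Q$ be the product of $J$ of those which do not. By the pigeonhole principle there is $W\in[(2\LL)^j,(4\LL)^j]$ such that
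\[
\cA:=\{a\sim W: a\mid Q,\ a\text{ has exactly $j$ prime factors}\}
\]
has at least $j^{-1}\binom Jj$ elements. Let $\cD$ be the set of primes $d\sim D$ not dividing $h$. We use the relations
\[
\LL=e^{o(j)},\qquad e^j=W^{o(1)},\qquad W=D^{o(1)},\qquad 2^JD=Q^{o(1)},\qquad Q=x^{o(1)}
\]
without comment. Since $J^2/(\LL j^2)\to\infty$, we also have
\begin{equation}\label{eq_theta}
\Theta:=\frac{|\cA|^2}W\ge\frac1{j^2}\Big(\frac{J^2}{4\LL j^2}\Big)^j\ge e^{1000j}.
\end{equation}

\subsection{Outline}

We deduce Theorems \ref{thm_sum}--\ref{thm_totient} from the following estimate. It saves a power of $e^j$, and it requires no multiplicative structure of the set $\cC$.

\begin{Theorem}\label{thm_tech}
Let $\cC$ be a set of integers $c$ with $0<|c|\le x/(WD)$ and $(c,h)=1$. Suppose that $x/100\le h+atc\le x$ for all $a\in\cA$, $t\in[D,2D]$ and $c\in\cC$. Then
\[
\sum_{a\in\cA}\sum_{d\in\cD}\sum_{c\in\cC}\big(\Lambda(h+adc)-\fS(hadc)\big)\ll e^{-7j}\frac{|\cA|x}W.
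\]
\end{Theorem}

The difficulty lies in the type II sums. Let $x^{1/10}\le M\le M'$ and $x/400\le MM'\le x$. We call $f$ \emph{bilinear} if $f=\alpha*\beta$, where $\alpha,\beta$ are bounded by $1$ and are supported on integers coprime to $h$ with $m\sim M$ and $n\sim M'$ respectively. We call $f$ \emph{balanced} if, in addition,
\begin{equation}\label{eq_balanced}
\sum_{X\in I,\ X\equiv u\ (\mathrm{mod}\ q)}f(X)\ll xD^{-3}
\end{equation}
for all intervals $I$, all $q\le D$ and all $u$.

Fix bilinear functions $f_i=\alpha_i*\beta_i$, $i=1,2$, with $f_2$ balanced. Let $1\le V\le W$. Let $\cR$ be a set of pairs $(a,a')$ of coprime divisors of $Q$ with $a,a'\sim V$, such that all products $aa'$ have the same number $s\le2j$ of prime factors. Put $\Delta:=1+|\cR|/V$. For $\psi:\Z\to\mathbb C$ define
\[
S(\psi):=\sum_{(a,a')\in\cR}\ \sum_{\substack{d,d'\in\cD\\ d\ne d'}}\ \sum_{\substack{X,X',\lambda\in\Z\\ adX-a'd'X'=\lambda h}}f_1(X)f_2(X')\,\psi(\lambda-ad+a'd').
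\]
Cauchy--Schwarz will reduce the type II sums to $S(\delta)$, where $\delta$ is the indicator function of $0$.

We apply the circle method to the quotient $\lambda$, that is, inside the progression $0\bmod h$, in the manner of \cite{Sal}. The arcs then do not depend on $h$, which may be as large as $x$. Put
\[
P:=D^\eta,\qquad H:=\lfloor D^{1-2\eta}\rfloor,\qquad\Psi(u):=\max(1-|u|,0),
\]
and define the major and minor arc parts of $\delta$ by
\[
K(n):=\frac1H\Psi\Big(\frac nH\Big)\sum_{q\le P}c_q(n),\qquad w:=\delta-K.
\]
Both are even, and $K(n)\ll D^{-1+4\eta}$. Only terms with $|\lambda|\le4VD$ contribute to $S(\delta)$, $S(K)$ and $S(w)$. We shall show that
\[
S(K)\ll xD^{1-\eta},\qquad S(w)\ll e^{3j}\Delta^{1/2}xD.
\]

Our framework for $S(w)$ comes from \cite{OAIc}, where $h=1$. There the Cauchy--Schwarz step, the subtraction of major arcs and multiplication by auxiliary primes lead to a graph on plane vectors with small determinants. Thin lattices are discarded, and divisibility by a prime is modelled by a random line. The graph is analysed through long closed walks, following \cite{HR,Pil}, and a fixed power of $\log x$ is saved.

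We obtain the much larger saving in Theorem \ref{thm_tech} through two changes. First, the auxiliary factor runs over all divisors of $Q$. A vertex then has about $\Theta$ neighbours, up to a factor $e^{O(j)}$. (This resembles G\'al's construction of large GCD sums \cite{Gal} and the Kikuchi matrices of \cite{WEM}.) At the same time $Q$ is small enough for us to fix all residues modulo $Q$. Secondly, each vertex carries just one large prime $d$. The graph then becomes a random submatrix of a fixed matrix, as in \cite{RV}, and the matrix Chernoff inequality replaces the combinatorial analysis of walks. Since (\ref{eq_theta}) needs $J\gg j\sqrt\LL$ and we need $Q\le x$, the argument requires $j\ll\sqrt\LL$. This is the source of the exponent $1/2$.

Sections \ref{sec_major} and \ref{sec_minor} treat $S(K)$ and $S(w)$. Section \ref{sec_types} contains the type I and type II estimates, and Section \ref{sec_proofs} completes the proofs.

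\section{Auxiliary lemmas}

We begin with standard consequences of a zero-free half-plane.

\begin{Lemma}\label{lem_qrh}
Let $\chi$ be a character of modulus $q\le x^2$ and let $R:=x^{1/10}$.
\begin{enumerate}
\item[(i)] For $|t|\le x^3$ and any interval $I\subset(D,2D]$,
\[
\sum_{p\in I}\chi(p)p^{it}\ll D^{19/20}+\mathbf 1_{\chi\text{ principal}}\frac D{1+|t|}.
\]
\item[(ii)] For $1\le u\le x$ we have $\sum_{m\le u}\mu(m)\chi(m)\ll u^{9/10}x^{o(1)}$.
\item[(iii)] If $1\le|k|\le x^3$, and $l$ is $1$ or a prime power, then
\[
\sum_{\substack{r\le R\\(r,k)=1}}\frac{\mu(r)}{\phi(rl)}\ll\frac{x^{-1/200}}{\phi(l)},\qquad
\sum_{\substack{r\le R\\(r,k)=1}}\frac{\mu(r)}{\phi(r)}\log\frac Rr=\fS(k)+O(x^{-1/200}).
\]
\end{enumerate}
\end{Lemma}

\begin{proof}
Put $\mathfrak q=q(|\Im z|+2)$. By Theorem A we have, for $\Re z\ge8/9$,
\[
\frac{L'}L(z,\chi)+\frac{\mathbf 1_{\chi\text{ principal}}}{z-1}\ll\log\mathfrak q,\qquad\frac1{L(z,\chi)}\ll_\epsilon\mathfrak q^\epsilon.
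\]
The first bound follows from the partial fraction expansion. The second follows from the Borel--Carath\'eodory and three circles theorems, exactly as under GRH (see \cite[Chapter 13]{MV}). The truncated Perron formula gives (i) and (ii).

The series $\sum_{(r,k)=1}\mu(r)\phi(l)\phi(rl)^{-1}r^{-z}$ equals $E(z)/\zeta(1+z)$. Here $E$ is an Euler product whose factors are $(1-p^{-1-z})^{-1}$ for $p\mid k$ and $1+O(p^{-2-\Re z})$ otherwise. Thus $E(z)\ll x^{o(1)}$ for $\Re z\ge-1/9$. Also $E(0)=\fS(k)$ when $l=1$. Perron's formula gives (iii).
\end{proof}

Omitting $O(\LL)$ primes, such as those dividing $h$, does not affect (i).

\begin{Lemma}\label{lem_shiu}
For $v\le D^3$ and any $u$,
\[
\sum_{X\le4x,\ X\equiv u\ (\mathrm{mod}\ v)}\tau(X)^2\ll\tau((u,v))^2\,\frac{x\LL^3}v.
\]
\end{Lemma}

\begin{proof}
Divide $X$ by $(u,v)$ and apply \cite[Theorem 1]{Shi}.
\end{proof}

\begin{Lemma}\label{lem_lattice}
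Let $\Gamma$ be a plane lattice and let $\cB$ be a parallelogram centred at $0$. There are a basis $b_1,b_2$ of $\Gamma$, of either orientation, and $B_1,B_2>0$ such that
\[
\cB\subset\{u_1b_1+u_2b_2:u_i\in[-B_i,B_i]\}\subset4\cB.
\]
In particular $B_1B_2\asymp\operatorname{area}(\cB)/\det\Gamma$. If $\Gamma\cap\epsilon\cB=\{0\}$ with $0<\epsilon\le1$, then $B_i\ll1/\epsilon$, and any translate of $\Gamma$ has $O(\operatorname{area}(\cB)/\det\Gamma+1/\epsilon)$ points in $\cB$.
\end{Lemma}

\begin{proof}
After a linear map, $\cB=[-1,1]^2$. Take a reduced basis, whose angle lies between $\pi/3$ and $2\pi/3$, and put $B_i=2/|b_i|$. A translate of $\Gamma$ has at most $(2B_1+1)(2B_2+1)$ points in $\cB$.
\end{proof}

\begin{Lemma}\label{lem_chernoff}\textbf{(Matrix Chernoff inequality)}
Let $\mathbf X_i$ be finitely many independent random positive semidefinite $n\times n$ matrices with $\|\mathbf X_i\|\le\kappa$. Then, for $u>0$,
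\[
\mathbb P\Big(\Big\|\sum\mathbf X_i\Big\|>e^2\Big\|\sum\mathbb E\mathbf X_i\Big\|+u\kappa\Big)\le ne^{-u}.
\]
\end{Lemma}

\begin{proof}
By \cite[Theorem 1.1]{Tro}, the probability that $\|\sum\mathbf X_i\|\ge t$ is at most $n(e\mu_0/t)^{t/\kappa}$ whenever $t\ge\mu_0:=\|\sum\mathbb E\mathbf X_i\|$.
\end{proof}

We also use Schur's test: the squared norm of a matrix is at most the largest absolute row sum times the largest absolute column sum.

\section{Major arcs}\label{sec_major}

On the major arcs the cancellation comes from character sums over the primes $d$.

\begin{Proposition}\label{prop_major}
We have $S(K)\ll xD^{1-\eta}$.
\end{Proposition}

\begin{proof}
As $|\cR|\le D^{o(1)}$, we may fix $(a,a')$. If $d=d'$ then $d\mid\lambda$. For each $d$ and each of the $O(W)$ values of $\lambda/d$, the sum of $|f_1(X)f_2(X')|$ is $O(x\LL^3)$. So we may include the terms $d=d'$, at a cost of $xD^{4\eta+o(1)}$. For each $\lambda$, Cauchy--Schwarz gives
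\begin{equation}\label{eq_mass}
\sum_{adX-a'd'X'=\lambda h}|f_1(X)f_2(X')|\le\sum_{n\le8xD}\tau_3(n)^2\ll xD\LL^8,
\end{equation}
where the sum on the left is over $d,d',X,X'$.

Fix $q\le P$ and put $Z=D^{10\eta}$. Split the range of each of $d,d',X,X'$ into $O(Z)$ intervals of relative length at most $1/Z$, and into classes modulo $q$. Fix also the class $\lambda_0$ of $\lambda$ modulo $q$. This gives $O(Z^4P^5)$ pieces, and $c_q(\lambda-ad+a'd')$ is constant on each of them. We separate the variables in one piece.

Let $d_0,d_0',X_0'$ be endpoints of the intervals for $d,d',X'$. Put $u=\log(adX/(a'd'X'))$, so that $u\ll1$ and $\lambda=a'd'X'(e^u-1)/h$. Inside $\Psi$ we replace $\lambda-ad+a'd'$ by
\[
n^*(u):=\frac{a'd_0'X_0'}h(e^u-1)-ad_0+a'd_0'.
\]
If either quantity is at most $H$ in absolute value, then $\lambda\ll WD$ and the two differ by $O(WD/Z)$. By (\ref{eq_mass}), the total error over all $q$ and all pieces is
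\[
\ll\frac{P^2}H\cdot\frac{WD}{ZH}\cdot WD\cdot xD\LL^8\le xD^{1-4\eta+o(1)}.
\]
Let $T=a'd_0'X_0'/(H|h|)$. Then $D^{2\eta}\ll T\le x^2$ and $T|h|\gg x$. Unless the piece contributes nothing, $\Psi(n^*(u)/H)$ is supported on an interval of length $O(1/T)$ on which $u\ll1$, and its derivative has total variation $O(T)$. Hence its Fourier transform is $O(T/(T^2+t^2))$.

The remaining condition is $adX\equiv a'd'X'+\lambda_0h\pmod{qh}$. Write $q=q_1q_2$, where $(q_2,h)=1$ and every prime factor of $q_1$ divides $h$. Modulo $q_2$ the condition is decided by the classes already fixed. Modulo $r:=q_1|h|$ it reads $adX\equiv\kappa a'd'X'$, where $\kappa=1+\lambda_0h\,\overline{a'd'X'}$ and the inverse is taken modulo $q_1$. The unit $\kappa$ is constant on the piece. So, apart from a factor at most $P/H$, the piece is
\begin{equation}\label{eq_piece}
\ll\frac D{\phi(r)}\sum_{\chi\bmod r}\int_{-\infty}^\infty\Big|\sum_d\chi(d)d^{it}\Big|\,|F_1(\chi,t)F_2(\bar\chi,-t)|\frac{T\,dt}{T^2+t^2}.
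\end{equation}
Here $F_i(\chi,t)=\sum f_i(X)\chi(X)X^{it}$, and each variable is restricted to its interval and its class modulo $q$.

The mean value theorem \cite[Theorem 6.4]{Mon} gives $\sum_\chi\int_{-U}^U|F_i|^2dt\ll(rU+x)x\LL^3$. Since $rT\gg x$, it follows that
\[
\frac1{\phi(r)}\sum_\chi\int_{-\infty}^\infty|F_1F_2|\frac{T\,dt}{T^2+t^2}\ll x\LL^4,
\]
and that the range $|t|>x^3$ contributes $O(\LL^4)$ to this expression.

Now let $|t|\le x^3$, and detect the class of $d$ by characters modulo $q$. By Lemma \ref{lem_qrh}(i), the sum over $d$ is $O(D^{19/20})$ unless the conductor of $\chi$ divides $q$ and $|t|\le D^{1/20}$. There are at most $q$ such characters, and each is constant on the support of the sum $F_2$. For these $\chi$ and $t$, partial summation and (\ref{eq_balanced}) give $F_2\ll xD^{-2}$. Their contribution to (\ref{eq_piece}) is therefore
\[
\ll\frac{qD^{1/20}}{\phi(r)T}\,D^2\cdot x\LL\cdot xD^{-2}\ll xD.
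\]
Thus (\ref{eq_piece}) is at most $xD^{2-1/20+o(1)}$. Summing over $q$ and the pieces multiplies this by $O(Z^4P^7/H)=O(D^{49\eta-1})$. The proposition follows because $50\eta<1/20$.
\end{proof}

\section{Minor arcs}\label{sec_minor}

We view $S(w)$ as a bilinear form on a graph. A \emph{vertex} is a triple $v=(d,m,n)$ with $d\in\cD$, $m\sim M$, $n\sim M'$ and $(mn,h)=1$. Write $X=mn'$ and $X'=m'n$, and put
\[
F(v)=\alpha_1(m)\beta_2(n),\qquad F'(v')=\alpha_2(m')\beta_1(n').
\]
Then $S(\psi)$ is the sum of $F(v)F'(v')\psi(\lambda-ad+a'd')$ over $(a,a')\in\cR$ and vertices $v,v'$ with $d\ne d'$ and
\begin{equation}\label{eq_edge}
admn'-a'd'm'n=\lambda h,\qquad\lambda\in\Z.
\end{equation}

\subsection{Degenerate vertices}

We call $(d,m,n)$ \emph{degenerate} if there are integers $y_1,y_2,\nu$, with $(y_1,y_2)\ne(0,0)$, such that
\begin{equation}\label{eq_degenerate}
dmy_2-ny_1=\nu h,\qquad|y_1|\le D^{1/4}M,\qquad|y_2|\le D^{-3/4}M',\qquad|\nu|\le D^{1/4}.
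\end{equation}

\begin{Lemma}\label{lem_degenerate}
The terms in which $v$ or $v'$ is degenerate contribute $O(xD^{4/5})$ to $S(w)$.
\end{Lemma}

\begin{proof}
We may fix $(a,a')$, and by symmetry we may suppose that $v$ is degenerate. If $y_1=0$ then $d\mid\nu$, and if $y_2=0$ then $n\mid\nu$. In either case $\nu=0$ and $y_1=y_2=0$. Hence $dmy_2$ and $ny_1$ are nonzero integers of size $O(xD^{1/4})$. Arguing as in (\ref{eq_mass}) for each $\nu$, we find at most $xD^{1/2+o(1)}$ degenerate vertices. Put $r=(dm,n)$.

Consider first the contribution to $S(K)$. Given $v$, the number $r'=(adm,a'n)\le4W^2r$ divides $\lambda$. So there are $O(1+WD/r')$ values of $\lambda$. Each determines $n'$ modulo $a'n/r'$, which leaves $O(r')$ values of $n'$, and then $d'm'$ is determined. Thus there are at most $(D+r)D^{o(1)}$ choices of $v'$. The sum of $r$ over all vertices is $O(xD\LL)$. The contribution is therefore at most $xD^{1/2+4\eta+o(1)}$.

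In $S(\delta)$ we have $\lambda=ad-a'd'$, which is nonzero and coprime to $aa'dd'$. Fix one solution of (\ref{eq_degenerate}) for each degenerate $v$.

\textbf{Case I: $\nu=0$.} Then $n/r$ divides $y_2$, so $r\ge D^{3/4}$. Also $r\mid\lambda$, so $(r,d)=1$ and $r\mid m$. By (\ref{eq_edge}) there is an integer $c$ with $mn'=h+a'd'c$ and $m'n=h+adc$. The condition $r\mid m$ fixes $c$ modulo $r$. By Cauchy--Schwarz and Lemma \ref{lem_shiu}, there are at most $xD^{-1+o(1)}/r$ terms for given $d,d',r$. Summing over $d,d'$ and $r\mid\lambda$ gives $xD^{1/4+o(1)}$.

\textbf{Case II: $\nu\ne0$.} By (\ref{eq_edge}) and (\ref{eq_degenerate}),
\[
n(ay_1n'-a'd'm'y_2)=h(\lambda y_2-a\nu n').
\]
As $(n,h)=1$, we can write $ay_1n'-a'd'm'y_2=\nu'h$ with $\nu'\in\Z$. The same equations now give
\begin{equation}\label{eq_plucker}
n\nu'=\lambda y_2-a\nu n',\qquad d(m\nu'-ay_1)=-a'd'(y_1+m'\nu).
\end{equation}
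The first shows that $\nu'\ll WD^{1/4}$, and the second that $d'\mid m\nu'-ay_1$. If $m\nu'=ay_1$, then (\ref{eq_degenerate}) gives $m\mid a\nu$, which is impossible since $0<|a\nu|<M$. So each $\nu'$ allows $O(\LL)$ values of $d'$, and then (\ref{eq_plucker}) determines $n'$ and $m'$. This case contributes at most $xD^{3/4+o(1)}$.
\end{proof}

\subsection{A model matrix}

Fix a partition $\cD=\cD_1\cup\cD_2$. Let $T_1,T_2\ge1$ and $\cT=[-T_1,T_1]\times[-T_2,T_2]$. Let $\ell\in\Z^2$ satisfy $(\ell_1,\ell_2,Q)=1$. For $G\mid Q$ the lattice
\[
\Gamma_G:=\{t\in\Z^2:\ell\cdot t\equiv0\ (\mathrm{mod}\ G)\}
\]
has determinant $G$. Let $\cG$ be the set of $G\mid Q$ with
\[
T_1T_2\le GD\LL\qquad\text{and}\qquad\Gamma_G\cap D^{-4/5}\cT=\{0\}.
\]
By Lemma \ref{lem_lattice}, if $G\in\cG$ and $\Gamma'$ is a coset of a sublattice of index $r$ in $\Gamma_G$, then
\begin{equation}\label{eq_count}
|\Gamma'\cap\cT|\ll D\LL/r+D^{4/5}.
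\end{equation}

We define a matrix $\bA$, which depends on $\ell$ only modulo $Q$. Its rows are the triples $(G,t,d)$ with $G\in\cG$, $0\ne t\in\Gamma_G\cap\cT$ and $d\in\cD_1$. Its columns are the triples $(G',t',d')$ of the same kind with $d'\in\cD_2$. The entry is
\[
w\big(\det(t,t')/g-ad+a'd'\big)\qquad\text{if }G=ga,\ G'=ga',\ (a,a')\in\cR,
\]
and is zero otherwise. Here $g=(G,G')$, and $g\mid\det(t,t')$ because $t,t'\in\Gamma_g$. By (\ref{eq_count}) there are at most $Q$ rows and at most $Q$ columns.

For every index we have $t\not\equiv0\pmod d$, since otherwise $t/d\in\Gamma_G\cap D^{-1}\cT$. For $d\in\cD$ and a line $\fl$ through the origin of $\mathbb F_d^2$, let $\Pi_{d,\fl}$ be the coordinate projection onto the indices $(G,t,d)$ with $t\bmod d\in\fl$.

\begin{Lemma}\label{lem_mean}
We have $\|\bA\|\le D$.
\end{Lemma}

\begin{proof}
Divide $\bA$ into blocks according to $(G,G')$. Each row or column of blocks has at most $|\cR|\le D^{o(1)}$ nonzero blocks. So it is enough to bound the norm of one block by $D^{1-\eta+o(1)}$.

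Since $a\Gamma_g\subset\Gamma_G$, the lattice $\Gamma_g$ has no nonzero point in $a^{-1}D^{-4/5}\cT$. By Lemma \ref{lem_lattice} it has a positively oriented basis in which the coordinates $u,u'$ of $t,t'$ satisfy $|u_i|,|u_i'|\le B_i$, where
\[
1\le B_i\le D^{4/5+o(1)},\qquad B_1B_2\le D^{1+o(1)}.
\]
We have $\det(t,t')/g=\det(u,u')$. Write $w(n)=\int_0^1\widehat w(\theta)e(n\theta)d\theta$, and let $\mathbf E_\theta$ be the matrix $(e(\theta\det(u,u')))$ on this box. The bilinear form of the block at vectors $\xi,\xi'$ is
\[
\int_0^1\widehat w(\theta)\sum_{u,u'}\mathbf E_\theta(u,u')\Big(\sum_d\xi(u,d)e(-\theta ad)\Big)\Big(\sum_{d'}\xi'(u',d')e(\theta a'd')\Big)d\theta.
\]
By Cauchy--Schwarz and Parseval's identity, the block has norm at most $\sup_\theta|\widehat w(\theta)|\,\|\mathbf E_\theta\|$.

We have
\[
\widehat w(\theta)=1-\sum_{q\le P}\ \sum_{\substack{b\bmod q\\(b,q)=1}}\Big(\frac{\sin\pi H(\theta-b/q)}{H\sin\pi(\theta-b/q)}\Big)^2.
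\]
The fractions are $P^{-2}$-separated, so all but the one nearest to $\theta$ contribute $O(P^6/H^2)=O(1/D)$. In particular $\widehat w\ll1$. Choose a reduced fraction $b/q$ with $q\le D/P$ and $|\theta-b/q|\le P/(qD)$.

If $q\le P$, then $\widehat w(\theta)\ll HP/D\le D^{-\eta}$, while trivially $\|\mathbf E_\theta\|\ll B_1B_2$. Suppose that $q>P$. The matrix $\mathbf E_\theta$ is the tensor product of $(e(\theta u_1u_2'))$ and its adjoint. Hence Schur's test gives
\[
\|\mathbf E_\theta\|\ll\sum_{|n|\le2B_1}\min(B_2,\|\theta n\|^{-1})\ll\Big(\frac{B_1}q+1\Big)(B_2+q\LL)\le D^{1-\eta+o(1)}.\qedhere
\]
\end{proof}

\begin{Lemma}\label{lem_blocks}
Let $\Pi=\Pi_{d,\fl}$ and $\Pi'=\Pi_{d',\fl'}$, where $d\in\cD_1$ and $d'\in\cD_2$. Then
\[
\|\Pi\bA\|^2\ll\Delta D\LL,\qquad\|\bA\Pi'\|^2\ll\Delta D\LL,\qquad\|\Pi\bA\Pi'\|\ll1.
\]
\end{Lemma}

\begin{proof}
Write $\bA=\bA_\delta-\bA_K$ according to $w=\delta-K$. The entries of $\bA_K$ are $O(D^{-1+4\eta})$. By (\ref{eq_count}), a row of $\bA_K$ has at most $D^{2+o(1)}$ nonzero entries, and a column of $\Pi\bA_K$ has at most $D^{4/5+o(1)}$. The same is true with rows and columns interchanged. Schur's test gives all three bounds for $\bA_K$.

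Next fix a row $(G,t,d)$ of $\bA_\delta$ and a pair $(a,a')$. A nonzero entry requires $\det(t,t')/g\equiv ad\pmod{a'}$, and $t'$ determines $d'$. The map $t'\mapsto\det(t,t')/g$ is a homomorphism from $\Gamma_{G'}$ to $\Z/a'\Z$, and $ad$ is a unit. So the solutions of the congruence, if there are any, form a coset of a sublattice of index $a'$. By (\ref{eq_count}) the row sum is $O(|\cR|D\LL/V)=O(\Delta D\LL)$. The column sums satisfy the same bound.

Finally we claim that each column $(G',t',d')$ of $\Pi\bA_\delta$ has at most one nonzero entry. Suppose that the rows $(G_i,t^{(i)},d)$, $i=1,2$, give such entries, with pairs $(a_i,a_i')$. Then
\begin{equation}\label{eq_unique}
\det(t^{(i)},t')=G_id-G'd'\equiv-G'd'\not\equiv0\pmod d.
\end{equation}
A nonzero linear form on the line $\fl$ is injective, so $t^{(1)}\equiv t^{(2)}\pmod d$. Since $G'\mid a_i'G_i$, the vector $a_1'a_2'(t^{(1)}-t^{(2)})/d$ belongs to $\Gamma_{G'}$. It also lies in $(8W^2/D)\cT\subset D^{-4/5}\cT$, so it vanishes. Thus $t^{(1)}=t^{(2)}$, and (\ref{eq_unique}) gives $G_1=G_2$. This proves the claim.

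By symmetry each row of $\bA_\delta\Pi'$ has at most one nonzero entry. Schur's test now gives the three bounds for $\bA_\delta$.
\end{proof}

\subsection{Random sampling}

Let $\bA_\ell$ be the submatrix of $\bA$ on the indices $(G,t,d)$ with $\ell\not\equiv0\pmod d$ and $\ell\cdot t\equiv0\pmod d$. Call $\ell$ \emph{bad} for $(T_1,T_2)$ if $\|\bA_\ell\|>e^j\LL^4\Delta^{1/2}$. Put $Y:=Q^2M$.

\begin{Lemma}\label{lem_sampling}
For given $T_1,T_2$, the number of bad $\ell\in[-Y,Y]^2$ is $O(Q^{-39}Y^2)$.
\end{Lemma}

\begin{proof}
Fix $\ell$ modulo $Q$, so that $\bA$ is fixed. Suppose first that the residues $\ell\bmod d$, $d\in\cD$, are independent and uniformly distributed. Let $\Pi_d$ be the projection belonging to the line $\ell\cdot t=0$, or zero if $\ell\equiv0\pmod d$. Put $\Pi^{(i)}=\sum_{d\in\cD_i}\Pi_d$, so that we may identify $\bA_\ell$ with $\Pi^{(1)}\bA\Pi^{(2)}$.

An index is selected with probability $(d-1)/d^2\le1/D$. Let $\bB$ be a fixed matrix with at most $Q$ columns, and apply Lemma \ref{lem_chernoff} to the matrices $\bB^*\Pi_d\bB$. With probability at least $1-Q\exp(-\LL^3)$ we get
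\begin{equation}\label{eq_sample}
\|\Pi^{(i)}\bB\|^2\le e^2\|\bB\|^2/D+\LL^3\max_{d\in\cD_i,\ \fl}\|\Pi_{d,\fl}\bB\|^2.
\end{equation}
Use this with $i=1$ for $\bB=\bA$ and for each of the $O(D^2)$ matrices $\bB=\bA\Pi_{d',\fl'}$. By Lemmas \ref{lem_mean} and \ref{lem_blocks},
\[
\|\Pi^{(1)}\bA\|^2\ll\LL^4\Delta D,\qquad\max_{d',\fl'}\|\Pi^{(1)}\bA\Pi_{d',\fl'}\|^2\ll\LL^3\Delta.
\]
Now condition on $\Pi^{(1)}$ and use (\ref{eq_sample}) with $i=2$ and $\bB=(\Pi^{(1)}\bA)^*$. We conclude that $\|\bA_\ell\|^2\ll\LL^6\Delta$, except with probability at most $Q^2\exp(-\LL^3)$.

Let $k=\lceil20(\log Q)/j\rceil$. We always have $\|\bA_\ell\|^{2k}\le(2Q)^{2k}\le\exp(\LL^2)$. Therefore
\begin{equation}\label{eq_trace}
\mathbb E\operatorname{tr}\big((\bA_\ell\bA_\ell^*)^k\big)\le2Q(\LL^4\Delta^{1/2})^{2k}.
\end{equation}

We transfer this to the average over the integer vectors $\ell\in[-Y,Y]^2$ in the fixed class modulo $Q$. Expand the trace. Each term is a product of $2k$ entries of $\bA$, multiplied by the indicator function of a condition on $\ell$ modulo an integer which is at most $(2D)^{2k}$ and is coprime to $Q$. The two averages of this indicator function differ by $O(Q(2D)^{2k}/Y)$. By the proof of Lemma \ref{lem_blocks}, the absolute row and column sums of $\bA$ are at most $D^2$. So the absolute values of the products add up to at most $QD^{4k}$.

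Our parameters satisfy $k\log D\ll\LL(\log\LL)^{-1/4}$, while $Y\ge x^{1/10}$. The total difference is thus $o(1)$, and (\ref{eq_trace}) holds for the new average with $3Q$ in place of $2Q$. By Markov's inequality, the proportion of bad $\ell$ is at most $3Qe^{-2jk}\le3Q^{-39}$.
\end{proof}

\subsection{The minor arc estimate}

It remains to cut the graph into parts that embed in the matrices $\bA_\ell$.

\begin{Proposition}\label{prop_minor}
We have $S(w)\ll e^{3j}\Delta^{1/2}xD$.
\end{Proposition}

\begin{proof}
By Lemma \ref{lem_degenerate} we may discard the degenerate vertices. In a random partition of $\cD$, a pair $(d,d')$ with $d\ne d'$ lies in $\cD_1\times\cD_2$ with probability $1/4$. So it is enough to bound, for a fixed partition, the part $S^*$ of the remaining sum in which $d\in\cD_1$ and $d'\in\cD_2$.

A \emph{lifted vertex} is a pair $(G,v)$, where $G\mid Q$ and $v=(d,m,n)$ is not degenerate. There are $O(2^JxD)$ of them. To each we attach the vector
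\[
U=(U_1,U_2):=(Gdm,n),
\]
whose coordinates are coprime to $h$. For each $(a,a')\in\cR$ there are $2^{J-s}$ integers $g$ such that $G=ga$ and $G'=ga'$ divide $Q$. Equation (\ref{eq_edge}) becomes $\det(U,U')=g\lambda h$. Thus $2^{J-s}S^*$ is a sum over pairs of lifted vertices.

Divide the lifted vertices into \emph{cells} according to the values of
\[
\rho=U_1\overline{U_2}\bmod h,\qquad i=\Big\lfloor\frac x{|h|}\log\frac{U_1}{U_2}\Big\rfloor.
\]
In a nonzero term the two lifted vertices have the same $\rho$. Moreover $U_1U_2'/(U_2U_1')\asymp1$ and
\[
\frac{U_1U_2'}{U_2U_1'}-1=\frac{\lambda h}{a'd'm'n}\ll\frac{|h|}x.
\]
So $|i-i'|\le C$ for an absolute constant $C$. The \emph{window} of the cell $(\rho,i)$ is the union of the cells $(\rho,i')$ with $|i-i'|\le C$.

Fix a nonempty cell and put $\sigma=e^{i|h|/x}$, with $i$ the index of the cell. Throughout its window we have $G\asymp G_0:=\sigma M'/(DM)$. The vectors $U$ lie in the lattice $\{U:U_1\equiv\rho U_2\ (\mathrm{mod}\ h)\}$ and in the parallelogram
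\[
\cB=\{U:|U_2|\le2M',\ |U_1-\sigma U_2|\le C'\sigma M'|h|/x\},
\]
where $C'$ is absolute. The area of $\cB$ is $\asymp G_0D|h|$, and $U_1\ll G_0DM$ on $\cB$. By Lemma \ref{lem_lattice}, the lattice is $\gamma\Z^2$ for an integer matrix $\gamma$ of determinant $h$ such that
\[
\cB\subset\gamma\cT\subset8\cB,\qquad T_1T_2\asymp G_0D,
\]
where $T_1,T_2$ are powers of $2$. Let $\ell$ be the first row of $\gamma$. The greatest common divisor of $\ell_1$ and $\ell_2$ divides both $h$ and $U_1$, so it equals $1$.

We check that $G\in\cG$ for every $(G,v)$ in the window. Clearly $T_1T_2\le GD\LL$. Suppose that $0\ne t\in\Gamma_G\cap D^{-4/5}\cT$. Then $\gamma t=(Gy_1,y_2)$ lies in $8D^{-4/5}\cB$, and so
\[
y_1\ll D^{1/5}M,\qquad y_2\ll D^{-4/5}M',\qquad G(dmy_2-ny_1)=\det(U,\gamma t)\ll GD^{1/5}|h|.
\]
The determinant is a multiple of $h$, and $(G,h)=1$. Hence (\ref{eq_degenerate}) holds, which is a contradiction. Since $G\Z^2\subset\Gamma_G$, it also follows that $T_1,T_2\le GD^{4/5}$. Together with $T_1T_2\asymp GD$ this gives $1\le T_1,T_2\le QD$. Consequently $\ell\in[-Y,Y]^2$, and the second row of $\gamma$ is $O(M')$.

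The map $(G,v)\mapsto(G,\gamma^{-1}U,d)$ is injective. It sends the window into the index set of $\bA_\ell$, because $\ell\cdot\gamma^{-1}U=Gdm$. Also $\det(\gamma^{-1}U,\gamma^{-1}U')=g\lambda$. So the terms of $2^{J-s}S^*$ whose first vertex lies in our cell make up a bilinear form in $\bA_\ell$, with coefficients bounded by $1$ and supported on the window.

If $\ell$ is not bad, this form is at most $e^j\LL^4\Delta^{1/2}$ times the size of the window. Every lifted vertex lies in $O(1)$ windows. These cells therefore contribute $O(e^j\LL^4\Delta^{1/2}2^JxD)$.

For the other cells, fix one of the $O(\LL^2)$ pairs $(T_1,T_2)$. Given $\ell$, the equation $\det\gamma=h$ determines the second row of $\gamma$ up to integer multiples of $\ell$. Any $n$ distinct nonzero vectors of $\Z^2$ satisfy $\sum1/|\ell|\ll\sqrt n$. Hence, by Lemma \ref{lem_sampling} and the inequality $M\le M'$, the number of possible $\gamma$ is
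\[
\ll\sum_{\ell\text{ bad}}\Big(1+\frac{M'}{|\ell|}\Big)\ll Q^{-39}Y^2+Q^{-19}YM'\ll Q^{-17}x.
\]
Different cells with the same $\gamma$ use disjoint rows of $\bA_\ell$, so together they contribute $O(Q^2)$. The cells with bad $\ell$ thus contribute $O(x)$ in all. Dividing by $2^{J-s}$, we obtain $S^*\ll(4e)^j\LL^4\Delta^{1/2}xD$, which is enough.
\end{proof}

\section{Type I and type II sums}\label{sec_types}

We first combine the two preceding sections.

\begin{Lemma}\label{lem_typeII}\textbf{(Type II estimate)}
If $f$ is bilinear and balanced, then
\[
\sum_{c\in\Z}\Big|\sum_{a\in\cA}\sum_{d\in\cD}f(h+adc)\Big|^2\ll e^{-16j}\Theta xD.
\]
\end{Lemma}

\begin{proof}
Expand the square. By Cauchy--Schwarz and Lemma \ref{lem_shiu}, each quadruple $(a,a',d,d')$ contributes $O(x\LL^3/(WD))$. So the terms with $d=d'$ give $O(\Theta x\LL^3)$.

Let $i$ be the least integer with $(4\LL)^i\ge e^{60j}$. If $(a,a')>e^{60j}$, then $a$ and $a'$ share at least $i$ primes. Since $j/J\le(4\LL)^{-1/3}$, the number of such pairs is at most
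\[
\binom Jj\binom ji\binom{J-i}{j-i}\le\binom Jj^22^j\Big(\frac jJ\Big)^i\le j^22^je^{-20j}|\cA|^2.
\]
They contribute $O(e^{-19j}\Theta xD)$.

Now consider the terms with $d\ne d'$ and $(a,a')=b$, for a fixed $b\le e^{60j}$. Write $a=ba_0$ and $a'=ba_0'$. Then $b$, $a_0d$ and $a_0'd'$ are pairwise coprime. Therefore $(X,X')$ has the form $(h+a'd'c,\,h+adc)$ if and only if
\[
a_0dX-a_0'd'X'=(a_0d-a_0'd')h\qquad\text{and}\qquad X\equiv h\pmod b.
\]
Detect the congruence by characters $\chi$ modulo $b$. These terms become an average of sums $\bar\chi(h)S(\delta)$, where $f_1=f\chi$, $f_2=\bar f$, $V=W/b$, and $\cR$ is the set of pairs $(a_0,a_0')$. Here $\Delta\le1+b\Theta$. By Propositions \ref{prop_major} and \ref{prop_minor}, the sum over all $b$ is $O(e^{93j}\Theta^{1/2}xD)$. The lemma follows from (\ref{eq_theta}).
\end{proof}

With $R=x^{1/10}$, define
\[
\Lambda^\sharp(n):=\sum_{\substack{r\mid n\\ r\le R}}\mu(r)\log\frac nr-\sum_{\substack{rl\mid n\\ r,l\le R}}\mu(r)\Lambda(l).
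\]

\begin{Lemma}\label{lem_typeI}\textbf{(Type I estimate)}
For $\cC$ as in Theorem \ref{thm_tech},
\[
\sum_{a\in\cA}\sum_{d\in\cD}\sum_{c\in\cC}\big(\Lambda^\sharp(h+adc)-\fS(hadc)\big)\ll xD^{-1/50}.
\]
\end{Lemma}

\begin{proof}
Put $k=adc$. Since $(k,h)=1$, every divisor of $h+k$ is coprime to $hk$. For $(r,h)=1$ we have
\[
\mathbf 1_{r\mid h+k}=\frac1{\phi(r)}\sum_{\chi\bmod r}\bar\chi(-h)\chi(k).
\]
Insert this, and the same formula for the modulus $rl$, into $\Lambda^\sharp(h+k)$. By Lemma \ref{lem_qrh}(iii), the principal characters give $\fS(hk)+O(x^{-1/300})$ for each of the $O(x)$ triples $(a,d,c)$.

For the other characters, we remove the factor $\log(h+adc)$ by partial summation in $d$. This is possible because the derivative of $\log(h+atc)$ is $O(1/D)$ on $[D,2D]$. We then write each modulus as $r_1r_2$, where $r_1$ is the conductor, and use $\phi(r_1r_2)\ge\phi(r_1)\phi(r_2)$. Up to a factor $\LL^{O(1)}$, we are left with sums
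\[
\sum_{1<r_1\le R^2}\frac1{\phi(r_1)}\sum_{\substack{\chi\bmod r_1\\\text{primitive}}}\Big|\sum_{|n|\le2x/D}\xi_n\chi(n)\Big|\,\Big|\sum_{\substack{d\in\cD,\ d\le t\\ d\nmid r_2}}\chi(d)\Big|,
\]
where $t$, $r_2\le R^2$ and the coefficients $\xi_n\ll W$ do not depend on $r_1$ or $\chi$.

By Lemma \ref{lem_qrh}(i), the range $r_1\le D^{1/40}$ contributes at most $xD^{-1/40+o(1)}$. By Cauchy--Schwarz and the large sieve \cite[Theorem 7.13]{IK}, a range $r_1\sim R_1$ with $D^{1/40}\le R_1\le R^2$ contributes
\[
\ll\frac{Wx^{1/2}}{R_1}\Big(R_1^2+\frac xD\Big)^{1/2}(R_1^2+D)^{1/2}\ll Wx\Big(\frac1{R_1}+\frac1{D^{1/2}}\Big)\le xD^{-1/40+o(1)}.\qedhere
\]
\end{proof}

\section{Proofs of theorems}\label{sec_proofs}

\begin{proof}[Proof of Theorem \ref{thm_tech}]
By Vaughan's identity \cite[Proposition 13.4]{IK}, for $X>R$ we have
\[
\Lambda(X)-\Lambda^\sharp(X)=\sum_{\substack{mn=X\\ m,n>R}}\mu(m)\sum_{\substack{l\mid n\\ l>R}}\Lambda(l).
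\]
Take $X=h+adc$. Then $(mn,h)=1$, and the inner sum is at most $\LL$. Splitting into ranges $m\sim M_1$ and $n\sim M_2$, we write the right side as a sum of $O(\LL)$ terms $\LL f(X)$. Each $f$ is bilinear, after interchanging the two factors if $M_1>M_2$.

Each $f$ is also balanced. Indeed, for fixed $n$ the conditions in (\ref{eq_balanced}) confine $m$ to an interval and to at most one class $u'$ modulo some $q'\le D$. Divide $m$ by $(u',q')$ and detect the resulting reduced class by characters. The coprimality conditions are imposed by passing to the modulus $q'|h|$. Lemma \ref{lem_qrh}(ii) then bounds the sum in (\ref{eq_balanced}) by $M_2M_1^{9/10}x^{o(1)}\ll x^{1-1/200}$.

By Cauchy--Schwarz in $c$ and Lemma \ref{lem_typeII}, the contribution of $\Lambda-\Lambda^\sharp$ is
\[
\ll\LL^2\Big(\frac x{WD}\Big)^{1/2}\big(e^{-16j}\Theta xD\big)^{1/2}=\LL^2e^{-8j}\frac{|\cA|x}W.
\]
Together with Lemma \ref{lem_typeI}, this proves the theorem.
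\end{proof}

\begin{proof}[Proof of Theorems \ref{thm_sum} and \ref{thm_shift}]
Let $\kappa=2$ if $h$ is odd, and $\kappa=1$ otherwise. Write $y=y(x)$ and put
\[
C_0=\frac x{16\kappa WD},\qquad u=\Big\lceil\frac{2\LL}{\log y}\Big\rceil,\qquad z=C_0^{1/u}=y^{1/2+o(1)}.
\]
Let $\cC^+$ be the set of numbers $\kappa p_1\cdots p_u$, where the $p_i$ are primes not dividing $h$, $p_i\sim z$ for $i<u$, and $p_1\cdots p_u\sim C_0$. Every $p_i$ lies in $(2^{-u}z,2z]\subset(2D,y]$.

There are at least $2z/\LL$ choices for each of $p_1,\dots,p_{u-1}$, and then at least $C_0(2z)^{1-u}/\LL$ choices for $p_u$. Each product occurs at most $u!\le\LL^{u/2}$ times. Since $u\log\LL=(2+o(1))j$, we get
\[
|\cC^+|\ge C_0\LL^{-3u/2}\ge e^{-4j}\frac x{WD}.
\]
For $a\in\cA$, $t\in[D,2D]$ and $c\in\cC^+$ we have $x/16<atc\le x/2$.

For Theorem \ref{thm_sum} take $x=h=N$ and $\cC=-\cC^+$. For Theorem \ref{thm_shift} take $\cC=\cC^+$. In both cases the hypotheses of Theorem \ref{thm_tech} hold and $hadc$ is even. Therefore
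\[
\sum_{a,d,c}\Lambda(h+adc)\ge|\cA||\cD||\cC|-O\Big(e^{-7j}\frac{|\cA|x}W\Big)\ge e^{-5j}\frac{|\cA|x}W.
\]
The number $adc$ has no prime factor above $y$. It determines $a,d,c$, because their prime factors lie in disjoint ranges. Proper prime powers contribute $O(x^{1/2}\LL^2)$. So the number of primes $h+adc$ is at least $e^{-6j}x/W\ge x\exp(-\sqrt\LL)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_totient}]
We use the pigeonhole argument of Erd\H{o}s \cite{Erd} and Pomerance \cite{Pom}. Define $x$ by $y(x)=\log X$, so that $\sqrt\LL(\log\LL)^4=\log\log X$. Let $r=\lfloor(\log X)/\LL\rfloor$. Consider the products $m$ of $r$ distinct primes supplied by Theorem \ref{thm_shift} with $h=1$. Their number is at least
\[
\big(xe^{-\sqrt\LL}/r\big)^r\ge X\exp(-\LL-2r\log\log X).
\]
Here $\LL\le(\log\log X)^2$ and
\[
r\log\log X\le\frac{\log X(\log\LL)^8}{\log\log X}\ll\frac{\log X(\log\log\log X)^8}{\log\log X}.
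\]
Each $\phi(m)$ is at most $X$ and has no prime factor above $\log X$. By Rankin's bound with $\sigma=1/\log\log X$, the number of such integers is at most
\[
X^\sigma\prod_{p\le\log X}(1-p^{-\sigma})^{-1}=\exp\Big(O\Big(\frac{\log X}{\log\log X}\Big)\Big).
\]
This gives the lower bound. The last assertion follows on combining it with (\ref{eq_pom}).
\end{proof}

\end{document}
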